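\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Step}{Step}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp Sobolev inequalities for spinors]
{Sharp Sobolev inequalities for spinors and\\
the spinorial Yamabe problem for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $M$ be a closed connected manifold of dimension $n\ge3$ with a fixed spin structure, and let $D_g$ be the Dirac operator of a smooth metric $g$. We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product of spinors and $(\cdot,\cdot)$ for its integral. We set
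$$p=\frac{2n}{n+1},\qquad q=\frac{2n}{n-1},\qquad N(\psi)=|\psi|^{q-2}\psi,\qquad \Lambda_n=\frac n2\,\omega_n^{1/n},$$
where $\omega_n$ is the volume of the unit $n$-sphere. The B\"ar--Hijazi--Lott invariant $\lambda^+_{\min}(g)$ is the infimum of the first positive Dirac eigenvalue over the metrics of volume one conformal to $g$. Replacing $D_g$ by $-D_g$ defines $\lambda^-_{\min}(g)$. By Ammann \cite{Amm1,Amm2}, $\lambda^+_{\min}(g)$ is also the largest $\lambda$ for which the Sobolev inequality
\begin{equation}\label{Sob}
\lambda\,(D_g\psi,\psi)\le\|D_g\psi\|_p^2
\end{equation}
holds for all $\psi\in W^{1,p}$. It equals $\Lambda_n$ on the round sphere \cite{Hij} and never exceeds $\Lambda_n$ \cite{Amm1,AGHM}. If it is less than $\Lambda_n$, then \eqref{Sob} has extremal spinors. These solve $D_g\psi=N(\psi)$ after normalization, and they correspond to the possibly degenerate conformal metrics which minimize the eigenvalue \cite{Amm2}. Finding them is the spinorial Yamabe problem.

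We address two questions. Which local curvature condition forces $\lambda^+_{\min}(g)<\Lambda_n$, as a nonzero Weyl tensor does in Aubin's theorem \cite{Aub} on the scalar problem? And does the spinorial problem have a minimizer for a generic metric, at least on some manifolds? Given an algebraic Weyl tensor $W$, with $|W|^2=\sum W_{ijkl}^2$, we define a symmetric endomorphism of the spinor space by
\begin{equation}\label{Theta}
\Theta(W)=|W|^2-\frac32\,{\sum_{i,j,k,l}}'\ \sum_{m,r}W_{ijmr}W_{klmr}\,e_ie_je_ke_l .
\end{equation}
Here $(e_i)$ is an orthonormal basis acting by Clifford multiplication, and a prime restricts a sum to distinct indices. We let $\Theta_g=\Theta(W_g)$, where $W_g$ is the Weyl tensor of $g$.

\begin{thm}\label{Main}
Let $M$ be any closed connected spin manifold of dimension $n\ge6$.

{\rm(i)} If $\Theta_g$ has a negative eigenvalue at some point, then $\lambda^\pm_{\min}(g)<\Lambda_n$, and both invariants are attained.

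{\rm(ii)} There is a nonempty set of smooth metrics $g$ on $M$, open in the $C^3$-topology, for which $\Theta_g$ is positive definite everywhere and
\begin{equation}\label{Strict}
\Lambda_n\,|(D_g\psi,\psi)|<\|D_g\psi\|_p^2
\end{equation}
for all $\psi\in W^{1,p}$ with $D_g\psi\ne0$. For these metrics $\lambda^\pm_{\min}(g)=\Lambda_n$, and neither invariant is attained.
\end{thm}

Thus in dimensions $n\ge6$ there is no manifold on which a generic conformal class contains a minimizer. No symmetry or topological condition is required, and harmonic spinors are allowed.

Earlier results point the other way. Ammann, Humbert and Morel \cite{AHM} obtained the strict inequality for conformally flat manifolds with invertible Dirac operator and nonzero mass endomorphism, up to a change of orientation. Ammann, Dahl, Hermann and Humbert \cite{ADHH} showed that this endomorphism is generically nonzero among metrics which are flat near a given point, when the $\alpha$-invariant vanishes. Perturbative results on spheres are in Isobe and Xu \cite{IX} and Isobe, Sire and Xu \cite{ISX}. Wei and Xu \cite{WX} give a further example of strict inequality, and record as open whether equality characterizes the round sphere. A strict inequality for all non conformally flat metrics in high dimensions was once announced; see the introduction of the preprint version of \cite{Amm2}, and compare \cite{SX}. Theorem \ref{Main} rules out such a statement and gives the curvature condition which replaces it.

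The method comes from Hebey's work \cite{Heb} on sharp Sobolev inequalities for vector valued maps. There, without a maximum principle for the system, solutions with at most the energy of one bubble are shown to concentrate only along a single bubble with a fixed direction in the target. Above a threshold dimension the region away from the bubble is negligible, and only the diagonal entry of a matrix in that direction survives. A strict pointwise inequality on these entries then forbids concentration, even when the coefficients vary along the sequence. Lemma \ref{Key} below is a statement of this kind, where the direction is a unit spinor and the matrix is $\Theta_g$. We apply it to oscillating metrics whose limit equation has no solution of low energy, so that compactness turns into nonexistence. Adding oscillations in stages goes back to Nash \cite{Nas}, and layered coefficients are classical in homogenization \cite{Tar}. The second order effect of a change of metric on Dirac eigenvalues, which underlies Step \ref{Torsion}, was studied in dimension three in \cite{DLV,FLV}.

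Part (i) is proved in Section \ref{S1}. Part (ii) is deduced from Lemma \ref{Key} in Section \ref{S2}. Section \ref{S3} contains applications, among them the solution of the problem for nonflat metrics with a parallel spinor. Lemma \ref{Key} is proved in Section \ref{S4}.

\section{Proof of the first part of Theorem \ref{Main}}\label{S1}

From now on $n\ge6$. Clifford multiplication satisfies $X\cdot X=-|X|^2$. Reversing its sign turns $D_g$ into $-D_g$ and does not affect $\Theta_g$, so we write all arguments for the plus sign. When $g$ is replaced by $f^2g$, we multiply spinors by $f^{-(n-1)/2}$, and their images under $D_g$ or $N$ by $f^{-(n+1)/2}$. This preserves our equations and the quantities $\|\psi\|_q$, $\|D_g\psi\|_p$ and $(D_g\psi,\psi)$.

For a field $h$ of $g$-symmetric endomorphisms of the tangent bundle, let
$$D[h]=\sum_ie_i\cdot\nabla_{he_i}+\tfrac12(\dv h)\cdot\ .$$
This operator is formally self-adjoint, and $D[w]=w^{1/2}D_gw^{1/2}$ for a positive function $w$. If $b$ is symmetric and positive with $\det b=1$, let $g^b$ be the metric for which $(be_i)$ is orthonormal. It has the volume form of $g$. Identifying spinors by means of $b$, as in \cite{BG}, we have
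\begin{equation}\label{Change}
D_{g^b}=D[b]+\tau(b),\qquad
\tau(b)=\frac14{\sum_{i,j,k}}' g\big(b^{-1}(\nabla_{be_i}b)e_j,e_k\big)\,e_ie_je_k .
\end{equation}
Indeed, in an orthonormal frame $(E_i)$ with dual frame $(E^i)$, a Dirac operator reads $\sum e_i(E_i+\frac12\dv E_i)+\frac18\sum'E^k([E_i,E_j])e_ie_je_k$. One takes $E_i=be_i$ with $\nabla e_i=0$ at the point considered. Only the skew part of $b^{-1}\nabla b$ contributes to the $3$-form $\tau(b)$. Hence, for small trace-free symmetric $A$,
$$\tau(e^A)=\tau_2(A)+O(|A|^2|\nabla A|),\qquad
\tau_2(A)=-\frac14{\sum_{i,j,k}}'\sum_m(\nabla_iA_{jm})A_{km}\,e_ie_je_k .$$

Let $g_e$ be the Euclidean metric, $D$ its Dirac operator, and $\rho=1+|y|$. A {\it centered bubble} is a spinor
$$\Psi(y)=f(y)\,(1-y)\cdot\psi_0,\qquad f(y)^2=n^{n-1}(1+|y|^2)^{-n},\qquad|\psi_0|=1 .$$
A {\it bubble} is obtained from a centered one by a translation and a dilation which preserves the $L^q$-norm. Bubbles satisfy $D\Psi=N(\Psi)$, $\int|\Psi|^q=\Lambda_n^n$, $|\Psi|\le C\rho^{1-n}$ and $|\nabla\Psi|\le C\rho^{-n}$. For a centered bubble, the symmetric part of $\langle e_i\partial_j\Psi,\Psi\rangle$ is $f^2\delta_{ij}=\frac1n|\Psi|^q\delta_{ij}$. So for every bubble, every symmetric $h$ and every real function $\zeta$,
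\begin{equation}\label{Trace}
\langle D[h](\zeta\Psi),\zeta\Psi\rangle=\tfrac1n\,\zeta^2(\tr h)\,|\Psi|^q .
\end{equation}

Set $(A_W)_{ij}=\frac16\sum W_{ikjl}y^ky^l$. In any coordinates, $g$ is conformal to $g_e^{\exp A}$ for a unique trace-free symmetric $A$. We call the coordinates {\it adapted} at a point if they are centered and orthonormal there, and the $2$-jet of $A$ is $A_W$, with $W$ the Weyl tensor at the point. Normal coordinates of a conformal metric whose Ricci tensor vanishes at the point have this property. Only their $3$-jet matters. Thus adapted coordinates are obtained from given ones by a cubic polynomial map which depends smoothly on the $2$-jet of $g$.

Fix a centered bubble $\Psi$, and for trace-free symmetric $A$ let
$$\|A\|^2=\int_{\R^n}|A|^2|\Psi|^q,\qquad Q_0(A)=\frac1{2n}\|A\|^2+(\tau_2(A)\Psi,\Psi).$$
We claim that
\begin{equation}\label{QW}
D[A_W]\Psi=0,\qquad Q_0(A_W)=c_n\langle\Theta(W)\psi_0,\psi_0\rangle ,
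\end{equation}
where $c_n=\int f^2|y|^4/(48n(n+2))>0$. The first identity holds because $A_W$ is trace-free, divergence-free, and annihilates $y$. For the second, the Bianchi identity gives $\partial_i(A_W)_{jm}-\partial_j(A_W)_{im}=-\frac12\sum W_{ijmr}y^r$. Hence
$$\tau_2(A_W)=\frac1{96}{\sum_{i,j,k}}'\sum_{m,r,u,v} W_{ijmr}W_{kumv}\,y^ry^uy^v\,e_ie_je_k .$$
For any $3$-form $\tau$,
\begin{equation}\label{Three}
\langle\tau\Psi,\Psi\rangle=f^2\big\langle(\tau+2\,y\wedge\tau-y\tau y)\psi_0,\psi_0\big\rangle .
\end{equation}
When $\tau=\tau_2(A_W)$, only the middle term is even in $y$. We use the identities $\sum W_{ikjl}W_{iljk}=\frac12|W|^2$ and $\sum_{m,r}W_{ijmr}W_{krml}=\frac12\sum_{m,r}W_{ijmr}W_{klmr}$. Up to the common factor $|y|^4/(n(n+2))$, they show that the spherical mean of $\frac12|A_W|^2$ is $\frac1{48}|W|^2$, and that the spherical mean of $2y\wedge\tau_2(A_W)$ is $-\frac1{32}$ times the sum in \eqref{Theta}. This proves \eqref{QW}.

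Suppose now that $\langle\Theta_g(x_0)\psi_0,\psi_0\rangle<0$, and let $W=W_g(x_0)$. We write adapted coordinates at $x_0$ as $x=\eps y$. Let $U=\zeta(\eps y)\Psi$, where $\zeta$ is a cutoff function supported in the chart and equal to $1$ near $0$, and let $F=D_gU-N(U)$. Since $A=\eps^2A_W+O(\eps^3|y|^3)$, formulas \eqref{Change}--\eqref{QW} give
$$|F|\le C\eps^3\rho^{3-n},\qquad (F,U)=\eps^4Q_0(A_W)+o(\eps^4),\qquad\int|U|^q=\Lambda_n^n+O(\eps^n).$$
The second relation uses dominated convergence and the integrability of $\rho^{5-2n}$. As $1<p<2$,
$$|D_gU|^p\le|U|^q+p\langle F,U\rangle+C\min\big(|U|^{2-q}|F|^2,|F|^p\big).$$
We use the first entry of the minimum for $|y|\le\eps^{-3/4}$, where its integral is $O(\eps^{9/2})$. We use the second for $\eps^{-3/4}\le|y|\le C/\eps$, where its integral is at most $C|\log\eps|(\eps^{3n/4}+\eps^{n(n-1)/(n+1)})$. Both are $o(\eps^4)$, and so
$$\frac{\|D_gU\|_p^2}{(D_gU,U)}\le\Lambda_n\Big(1+\Lambda_n^{-n}Q_0(A_W)\eps^4+o(\eps^4)\Big)<\Lambda_n$$
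for small $\eps$. With the existence theorem of \cite{Amm2}, this proves (i).

\section{Proof of the second part of Theorem \ref{Main}}\label{S2}

Let $\cH$ be the space of spinors of class $H^{1/2}$ on $M$, or of class $\dot H^{1/2}$ on $\R^n$. Then $\cH\subset L^q$ and $L^p\subset\cH^*$. We work with operators $P=D_g+\beta+\Pi$. Here $\beta$ is a smooth $3$-form, and $\Pi$ is a symmetric operator of finite rank with smooth kernel, taken to be zero on $\R^n$. A {\it weight} is a measurable function $K$ with $0\le K\le1$. We say that $(P,K)$ has the {\it gap property} if $P$ is injective and no $\psi\in\cH\setminus\{0\}$ satisfies
\begin{equation}\label{Eq}
P\psi=\pm KN(\psi),\qquad\int K|\psi|^q\le\Lambda_n^n .
\end{equation}
We call the integral the energy of $\psi$. The gap property is unchanged when $(P,K)$ is replaced by $(w^{1/2}Pw^{1/2},w^{q/2}K)$. The plan is to start from a weight which is very small on most of $M$, raise it to $1$ by oscillations of the metric, and remove $\beta$ at the end.

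We need the following fact on $\R^n$:
\begin{equation}\label{Flat}
\begin{gathered}
\text{if $K$ is a weight, $\Psi\in\cH\setminus\{0\}$ and $D\Psi=KN(\Psi)$, then }{\textstyle\int} K|\Psi|^q\ge\Lambda_n^n,\\
\text{with equality only if $K=1$ and $\Psi$ is a bubble.}
\end{gathered}
\end{equation}
Indeed, the energy $E$ is positive, and \eqref{Sob} on the sphere gives $\Lambda_nE\le(\int K^p|\Psi|^q)^{2/p}\le E^{1+1/n}$. In case of equality $\Psi$ is extremal, so $K$ is constant where $\Psi\ne0$, and the constant is $1$. By Borrelli, Malchiodi and Wu \cite{BMW}, the solutions of $D\Psi=N(\Psi)$ with energy $\Lambda_n^n$ are the bubbles, and these have no zeros.

\medskip We now describe the oscillations. Let $\phi$ be a function without critical points on an open set. A {\it polarization} is a pair $B_1,B_2$ of smooth commuting fields of trace-free symmetric endomorphisms such that $B_i\nabla\phi=0$ and $\tr(B_iB_j)=\delta_{ij}$. An {\it amplitude} is a function $a=\chi^3\le1$ with $\chi\ge0$ smooth. Let $B(t)=\cos t\,B_1+\sin t\,B_2$, denote means in $t$ by a bar, and set
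$$w=\big(\det\overline{e^{aB}}\big)^{1/n},\qquad b(x,t)=w\,e^{aB(t)}\big(\overline{e^{aB}}\big)^{-1}.$$
The {\it wave} of frequency $\kappa$ is $b_\kappa(x)=b(x,\kappa\phi(x))$. A {\it plane wave} is a wave on $\R^n$ with $\phi$ linear and $B_i$, $a$ constant. We have
$$\det b=1,\qquad\bar b=w,\qquad w^n\ge1+\tfrac12a^2,\qquad\log b=aB+O(a^2).$$
Moreover $(\partial_tb)\nabla\phi=0$, while $b^{-1}\partial_tb$ and $b^{-1}\partial_ab$ are symmetric. Therefore $\dv b_\kappa$ and $\tau(b_\kappa)$ contain no factor $\kappa$. They are fixed smooth functions of $(x,\kappa\phi(x))$, and
\begin{equation}\label{Lower}
|\dv b_\kappa|\le C(a+|\nabla a|),\qquad|\tau(b_\kappa)|\le Ca^2 .
\end{equation}
Both vanish for a plane wave.

Let $\xi=\nabla\phi/|\nabla\phi|=e_1$. Let $W[B]$ be the Weyl part of the curvature tensor whose only nonzero components, up to symmetries, are $R_{1i1j}=-|d\phi|^2B_{ij}$. Then $W[B]_{1i1j}=\frac{n-3}{n-2}R_{1i1j}$, so $W[B(t)]\ne0$. Note that $|\nabla a|\le Ca^{2/3}$ and $|\nabla^2a|\le Ca^{1/3}$. Differentiating the metric twice, we find that if $x\to x_0$, $a(x)\to0$ and $\kappa\to\infty$, then
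\begin{equation}\label{WeylWave}
W_{g^{b_\kappa}}(x)=W_g(x_0)+\kappa^2a(x)\,W[B(\kappa\phi(x))]+o\big(1+\kappa^2a(x)\big).
\end{equation}

For an orthogonal projection $\pi$ of rank three, let $W_\pi$ be the Weyl tensor of $S^3\times\R^{n-3}$, where $\pi$ projects onto $TS^3$. A polarization at a point is {\it compatible} with $\pi$ if there is an orthogonal projection $\pi'$ of rank three, with $|\pi-\pi'|\le\delta$, such that $\pi'$, $B_1$ and $B_2$ have $n-2$ common orthonormal eigenvectors in $\xi^\perp$. The constant $\delta>0$ depends only on $n$. It is chosen so that Step \ref{Positive} holds, and so that compatibility implies
\begin{equation}\label{Cone}
\Theta\big(sW_\pi+tW[B(\vartheta)]\big)>0\quad\text{for all $\vartheta$ and all }(s,t)\ne(0,0).
\end{equation}
Let us check that \eqref{Cone} can be achieved. Take orthonormal $u_1,\dots,u_4\in\xi^\perp$, with $u_1,u_2$ in the range of $\pi'$ and $u_3,u_4$ in its kernel. In this frame, $W_{1212}+W_{3434}-W_{1313}-W_{2424}$ is $1$ for $W_{\pi'}$ and $0$ for $W[B(\vartheta)]$. So these two tensors are linearly independent. Both are invariant under $n-2$ coordinate reflections, and a $4$-form with this invariance is zero. Thus $\Theta(W)=|W|^2$ on their span, and \eqref{Cone} follows by compactness for small $\delta$.

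\medskip Consider now, on $M$ or on $\R^n$, metrics $g_\alpha$ with orthonormal frames $(I_\alpha e_i)$, where $(e_i)$ is orthonormal for a fixed metric $g$. The $I_\alpha$ are uniformly bounded products of fields $b$ as in \eqref{Change}, and we use them to identify spinors. Let $P_\alpha=D_{g_\alpha}+\beta_\alpha+\Pi$, and let $\psi_\alpha$ solve \eqref{Eq} for $(P_\alpha,K_\alpha)$. We say that $(\psi_\alpha)$ {\it blows up minimally} at points $x_\alpha\to x_0$ and scales $\eps_\alpha\to0$ if two conditions hold. First,
\begin{equation}\label{Inv}
\|\psi\|_q\le C\|P_\alpha\psi\|_p\quad\text{for all }\psi\in\cH\text{ and all }\alpha .
\end{equation}
Second, write $x=x_\alpha+\eps_\alpha y$ in a fixed chart. In the variable $y$, we require that $I_\alpha$ tends locally uniformly to a constant, that $K_\alpha\to1$ locally in measure, and that $\eps_\alpha^{(n-1)/2}\psi_\alpha$ tends in $L^2_{loc}$ to a centered bubble of the limiting flat metric.

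\begin{lem}\label{Key}
Minimal blow-up is impossible in each of the following cases.

{\rm(a)} There are $d_\alpha\le1$ with $\eps_\alpha/d_\alpha\to0$ such that $\beta_\alpha=0$ on the ball of radius $d_\alpha$ about $x_\alpha$. After rescaling this ball to unit size, $d_\alpha^{-2}g_\alpha$ converges in $C^3$ to a metric with $\Theta>0$ at the center.

{\rm(b)} Near $x_0$ we have $g_\alpha=g$, $\Theta_g>0$, $|\beta_\alpha|\le Ca^2$ and $1-K_\alpha\ge a^2/C$, where $a$ is an amplitude with $a(x_0)=0$.

{\rm(c)} Near $x_0$ we have $\beta_\alpha=0$, and the $I_\alpha$ are waves with a fixed $\phi$, with frequencies $\kappa_\alpha\to\infty$, and with smoothly convergent $B_1,B_2,\chi$. Their amplitudes $a_\alpha$ at $x_\alpha$ tend to $0$. Moreover, either $W_g(x_0)=W_\pi$ and the limit polarization at $x_0$ is compatible with $\pi$, or $\eps_\alpha^2=o\big(a_\alpha\min(1,\kappa_\alpha^2\eps_\alpha^2)\big)$.
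\end{lem}

We assume the lemma until Section \ref{S4}, and pass to subsequences without mention. For symmetric operators on $M$, we write $P_\alpha\to P$ if the $P_\alpha:\cH\to\cH^*$ are uniformly bounded, $P_\alpha\varphi\to P\varphi$ in $\cH^*$ for every smooth $\varphi$, and
\begin{equation}\label{Gar}
\|\psi\|_{\cH}\le C\big(\|P_\alpha\psi\|_{\cH^*}+\|\psi\|_2\big).
\end{equation}

\begin{Step}\label{Profile}
Assume that $P_\alpha\to P$, that $K_\alpha\to K$ weakly-$*$, that $(P,K)$ has the gap property, and that no $(P_\alpha,K_\alpha)$ has it. Then \eqref{Inv} holds. Moreover, there are solutions $\psi_\alpha$ of \eqref{Eq}, points $x_\alpha\to x_0$ and scales $\eps_\alpha\to0$ such that $\eps_\alpha^{(n-1)/2}\psi_\alpha(x_\alpha+\eps_\alpha y)$ converges in $L^2_{loc}$ to a nonzero $\Psi\in\dot H^{1/2}$, called the profile.
\end{Step}

\begin{proof}
We have $\|\psi\|_\cH\le C\|P_\alpha\psi\|_{\cH^*}$ for large $\alpha$. Otherwise \eqref{Gar} and the compactness of $\cH\subset L^2$ would produce a nonzero element of $\ker P$. This gives \eqref{Inv}, so the failure of the gap property provides nonzero solutions $\psi_\alpha$. They are bounded in $\cH$, and $\|\psi_\alpha\|_q\le C\|\psi_\alpha\|_q^{q-1}$ keeps them away from $0$ in $L^q$. Their weak limit satisfies \eqref{Eq} for $(P,K)$, hence is zero.

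By G\'erard \cite{Ger}, a bounded sequence in $\dot H^{1/2}$ which does not tend to $0$ in $L^q$ has a nonzero weak limit point after suitable translations and dilations. We apply this with a partition of unity. The scales tend to $0$ because $\psi_\alpha\rightharpoonup0$.
\end{proof}

Testing against rescaled smooth spinors shows that the profile solves the equation obtained by taking weak limits of the rescaled coefficients. Its energy is at most $\Lambda_n^n$. Uniformly bounded terms of order zero, the operator $\Pi$, and operators whose norm from $\cH$ to $\cH^*$ tends to $0$ all disappear in this limit. We call their sums {\it negligible}. If the rescaled $I_\alpha$ tend to a constant, then \eqref{Flat} shows that the limit weight is $1$ and that the profile is a bubble. After moving $x_\alpha$ by $O(\eps_\alpha)$ and multiplying $\eps_\alpha$ by a constant, the blow-up is then minimal.

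\begin{Step}\label{Plane}
There is $\eta>0$, depending only on $n$, with the following properties. For a wave on $M$ with $a\le\eta$, we have $D[b_\kappa]\to D[w]$ as $\kappa\to\infty$. For a plane wave $b$ with $0<a\le\eta$, the metric $g_e^b$ has $\Theta>0$ everywhere, and $(D[b],1)$ has the gap property.
\end{Step}

\begin{proof}
Let $T=D[b_\kappa-1]$. By \eqref{Lower}, $\|T\psi\|_2\le C_n\eta\|\nabla\psi\|_2+C\|\psi\|_2$ with $C$ independent of $\kappa$. If $C_n\eta\le\frac14$, the Lichnerowicz formula gives $\|T\psi\|_2\le\frac12\|(D_g^2+m^2)^{1/2}\psi\|_2$ for large $m$. Give $\cH$ the norm $\|(D_g^2+m^2)^{1/4}\psi\|_2$. Since $T$ is symmetric, interpolation shows that its norm from $\cH$ to $\cH^*$ is at most $\frac12$. This yields \eqref{Gar}. For smooth $\varphi$, $D[b_\kappa]\varphi$ tends to $D[w]\varphi$ weakly in $L^2$, hence strongly in $\cH^*$.

A plane wave metric is invariant under $n-1$ coordinate reflections through each point, so $\Theta=|W|^2$. Its Weyl tensor is $\kappa^2(aW[B]+O(a^2))$, which is nonzero for small $a$. The interpolation argument, with $m=0$, shows that $D[b]-D$ has norm $O(a)$.

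Suppose the gap property fails for plane waves with $a_\alpha\to0$ and $\phi=x^1$. As in Step \ref{Profile}, and by \eqref{Flat}, translates and dilates of the solutions converge to a centered bubble. Let $c_\alpha$ be the frequency after this dilation. Dilate once more, to a scale $\eps_\alpha$ such that $\eps_\alpha^2=o(a_\alpha\min(1,c_\alpha^2))$. The frequency becomes $\kappa_\alpha=c_\alpha/\eps_\alpha\to\infty$, and by periodicity we may take $x_\alpha\to0$. This contradicts Lemma \ref{Key}(c).
\end{proof}

\begin{Step}\label{Scales}
In Step \ref{Profile}, assume that $K_\alpha=K$ is smooth and positive. Assume also that $I_\alpha-b_{\kappa_\alpha}\to0$ uniformly and that $P_\alpha-D[b_{\kappa_\alpha}]$ is negligible, for a wave with $a\le\eta$ and $\kappa_\alpha\to\infty$. Then $K(x_0)=1$, the blow-up can be taken minimal, and either $a(x_0)=0$ or $\kappa_\alpha\eps_\alpha\to0$.
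\end{Step}

\begin{proof}
The profile solves $D[b_\infty]\Psi=K(x_0)N(\Psi)$, where $b_\infty$ is the weak limit of $b_{\kappa_\alpha}(x_\alpha+\eps_\alpha y)$. So $K(x_0)^{1/(q-2)}\Psi$ solves the equation with weight $1$, and has energy at most $K(x_0)^{n-1}\Lambda_n^n$.

Suppose $a(x_0)>0$. If $\kappa_\alpha\eps_\alpha\to\infty$, then $b_\infty=w(x_0)>1$, and by \eqref{Flat} the energy is at least $w(x_0)^n\Lambda_n^n$, a contradiction. If $\kappa_\alpha\eps_\alpha$ has a finite positive limit, then $b_\infty$ is a plane wave, and Step \ref{Plane} gives a contradiction. In the remaining cases the rescaled waves converge locally uniformly to a constant, and \eqref{Flat} applies.
\end{proof}

The next step produces a prescribed $3$-form by a change of metric which does not affect the leading part of the curvature of a wave.

\begin{Step}\label{Torsion}
Let $b_\kappa$ be a wave on $(M,g)$, and let $\omega$ be a smooth $3$-form with compact support in an open set $V$. There are metrics $\tilde g_\kappa$, with frames $(\tilde I_\kappa e_i)$ as above, such that $\tilde I_\kappa=b_\kappa$ outside a fixed compact subset of $V$, $|\nabla^m(\tilde I_\kappa-b_\kappa)|=o(\kappa^m)$ for $0\le m\le3$, and
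$$D_{\tilde g_\kappa}=D_{g^{b_\kappa}}+\omega_\kappa+o(1)$$
in the norm of operators from $\cH$ to $\cH^*$. The $3$-forms $\omega_\kappa$ are uniformly bounded and tend weakly to $\omega$.
\end{Step}

\begin{proof}
The mean in $t$ of the pullback by $b$ is a positive, hence invertible, map on $3$-forms. So there is $\Omega$, with the support of $\omega$, such that $\omega_\kappa=b_\kappa^*\Omega\rightharpoonup\omega$. A compactly supported smooth function is a difference of two squares of smooth functions with slightly larger support. Hence $\Omega$ is a finite sum of forms $\gamma^2dx^1\wedge dx^2\wedge dx^3$, each with $\gamma$ compactly supported in a chart contained in $V$. We add these forms one at a time.

Let $g'$ have frame $(Ie_i)$, where $|\nabla^mI|\le C_m\mu^m$ for all $m$ and $\mu$ is large. Let $\nu=\mu^{1+\epsilon}$ with $\epsilon>0$ fixed. Let $f_1,f_2,f_3$ be the Gram--Schmidt orthonormalization of $dx^1,dx^2,dx^3$ for $g'$, and define $\gamma_1>0$ by $dx^1\wedge dx^2\wedge dx^3=\frac12\gamma_1^2\,dx^1\wedge f_2\wedge f_3$. Set
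\begin{gather*}
S(t)=\cos t\,(f_2\otimes f_2-f_3\otimes f_3)+\sin t\,(f_2\otimes f_3+f_3\otimes f_2),\\
c=\exp\big(\nu^{-1/2}\gamma\gamma_1S(\nu x^1)\big).
\end{gather*}
We apply \eqref{Change} to $g'$ and $c$. The skew part of $c^{-1}\partial_tc$ is $-\frac1{2\nu}\gamma^2\gamma_1^2[S,\partial_tS]+O(\nu^{-3/2})$, and $[S,\partial_tS]$ maps $f_2$ to $-2f_3$ and $f_3$ to $2f_2$. Hence
$$\tau(c)=\gamma^2dx^1\wedge dx^2\wedge dx^3+O(\nu^{-1/2}+\mu/\nu).$$
This form acts by the Clifford multiplication of $g'$, that is, through its pullback by $I$.

It remains to show that $D[c-1]$, formed with $g'$, tends to $0$ in norm. Since $\partial_tc$ annihilates $dx^1$, in a fixed trivialization we have $D[c-1]=T+Z$. Here $T$ is purely of first order with coefficients $O(\nu^{-1/2})$, and
$$Z=\nu^{-1/2}\big(z_1\cos\nu x^1+z_2\sin\nu x^1\big)+O(\mu/\nu),\qquad|\nabla^mz_i|\le C_m\mu^{m+1}.$$
The norm of $T:H^1\to L^2$ is $O(\nu^{-1/2})$. As $T+Z$ is symmetric, the norm of $T:L^2\to H^{-1}$ is $O(\mu\nu^{-1/2})$. By interpolation, $T:\cH\to\cH^*$ has norm $O((\mu/\nu)^{1/2})$.

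The oscillating part of $Z$ has norm $O(\mu\nu^{-1/2})$ on $L^2$. Each integration by parts in $x^1$ gains a factor $\mu/\nu$. After finitely many, this part is written as $\partial_1Y+Z'$ with $|Y|+|Z'|\le C\mu\nu^{-3/2}$. Its norm from $H^1$ to $H^{-1}$ is thus $O(\mu\nu^{-3/2})$, and its norm from $\cH$ to $\cH^*$ is $O(\mu/\nu)$.

Finally, $|\nabla^m(cI-I)|\le C_m\nu^{m-1/2}$, so we can repeat the construction with $(cI,\nu)$ in place of $(I,\mu)$. We start from $(b_\kappa,\kappa)$ and take $\epsilon$ so small that the last frequency is at most $\kappa^{7/6}$. Then $\nu^{m-1/2}=o(\kappa^m)$ for $m\le3$ at every stage.
\end{proof}

Let $m_0$ be the minimum of $\dim\ker D_g$ over all metrics on $M$.

\begin{Step}\label{Build}
There are a metric $g$ on $M$ with $\Theta_g>0$ everywhere, and an operator $\Pi$ of rank $m_0$, such that $(D_g+\Pi,1)$ has the gap property.
\end{Step}

\begin{proof}
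{\it The initial data.} Fix a Morse function $\phi$ and a metric with $\dim\ker D=m_0$. In normal coordinates at each critical point of $\phi$, glue in the metric of $S^3\times\R^{n-3}$ by a cutoff. This change is $C^1$-small when its support is small, so it does not increase the dimension of the kernel. Call the result $g_0$. Let $\Pi_0$ be the projection onto $\ker D_{g_0}$, and let $P_0=D_{g_0}+\Pi_0$. Let $\cO_r$ be the union of the open balls of radius $r$ about the critical points.

For small $r$, the pair $(P_0,K)$ has the gap property for every weight with $K\le r$ outside $\cO_{2r}$. If not, Step \ref{Profile} applies with limit weight $0$. By \eqref{Flat} we get a minimal blow-up at a critical point of $\phi$. There $\Theta_{g_0}=|W_\pi|^2>0$, which contradicts Lemma \ref{Key}(a). We fix such an $r$, so small that $g_0$ is the product metric on $\cO_{3r}$.

\smallskip{\it The polarization.} In dimension $m=n-1\ge5$, the symmetric matrices with at most two distinct eigenvalues form a finite union of submanifolds of codimension at least
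$$\tfrac12m(m+1)-2-\tfrac14m^2>n .$$
By transversality, there is a field $G$ of symmetric endomorphisms of $\xi^\perp$, on $M\setminus\cO_{r/2}$, with at least three distinct eigenvalues at every point. On $\partial\cO_r$ we can take it as close as we like to the compression of $\pi$ to $\xi^\perp$. Orthonormalize $1,G,G^2$, and extend the last two fields by zero on $\xi$. This gives a polarization $B_1,B_2$.

If the approximation is close enough, this polarization is compatible with $\pi$ on $\partial\cO_r$. Indeed, as $G$ tends to the compression, its orthonormal eigenbases subconverge to an eigenbasis of the compression. At least $n-2$ of the limit vectors have eigenvalue $0$ or $1$, and are therefore eigenvectors of $\pi$. Conjugating $\pi$ by the small rotation which relates the two bases gives $\pi'$.

Choose an amplitude $a_*\le\eta$ whose zero set is $\overline{\cO}_r$. Choose an amplitude $a_0\le\eta$ which vanishes near $\overline{\cO}_r$ and is positive outside $\cO_{2r}$. Let $w_*$ and $w_0$ be the corresponding functions $w$, and set
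$$K_j=(w_0^{J-j}w_*)^{-q/2},\qquad0\le j\le J .$$
We fix $J$ so large that $K_0\le r$ outside $\cO_{2r}$. Note that $\{K_j=1\}=\overline{\cO}_r$.

\smallskip{\it Raising the weight.} We construct operators $P_j=D_{g_j}+\beta_j+\Pi_j$ such that $(P_j,K_j)$ has the gap property and $\Pi_j$ has rank $m_0$. We also require that $B_1,B_2$ be a polarization for $g_j$, and that $g_j=g_0$ and $\beta_j=0$ near $\overline{\cO}_r$.

Given $P_j$, let $b_\kappa$ be the wave of amplitude $a_0$ on $(M,g_j)$, and let
$$P^\kappa=D[b_\kappa]+w_0\beta_j+w_0^{1/2}\Pi_jw_0^{1/2}.$$
By \eqref{Change}, this operator has the required form, with metric $g_j^{b_\kappa}$ and $3$-form $w_0\beta_j-\tau(b_\kappa)$. The $B_i$ remain a polarization because they commute with $b_\kappa$. By Step \ref{Plane}, $P^\kappa\to w_0^{1/2}P_jw_0^{1/2}$, and this limit has the gap property with weight $K_{j+1}$. If $(P^\kappa,K_{j+1})$ failed to have it for arbitrarily large $\kappa$, Step \ref{Scales} would give a minimal blow-up at a point of $\overline{\cO}_r$. Lemma \ref{Key}(a) forbids this. We let $P_{j+1}=P^\kappa$ for one large $\kappa$.

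\smallskip{\it The last wave.} Let now $b_\kappa$ be the wave of amplitude $a_*$ on $(M,g_J)$, and let $\bar\tau$ be the weak limit of $\tau(b_\kappa)$. It is smooth, and $|\bar\tau|\le Ca_*^2$. Let $0\le\zeta\le1$ be a cutoff equal to $1$ near $\overline{\cO}_r$. As its support shrinks to $\overline{\cO}_r$, the form $\zeta\bar\tau/w_*$ tends uniformly to $0$. By Step \ref{Profile}, \eqref{Flat} and Lemma \ref{Key}(b), we can fix $\zeta$ so that $(P_J+\zeta\bar\tau/w_*,K_J)$ has the gap property. Equivalently, with $\Pi=w_*^{1/2}\Pi_Jw_*^{1/2}$, the operator
$$P_\infty=D[w_*]+w_*\beta_J+\zeta\bar\tau+\Pi$$
has the gap property with weight $1$.

Apply Step \ref{Torsion} with $V=M\setminus\overline{\cO}_r$ and $\omega=w_*\beta_J-(1-\zeta)\bar\tau$. We obtain metrics $\tilde g_\kappa$ such that $D_{\tilde g_\kappa}+\Pi\to P_\infty$. Consider points $x_\alpha\to x_0$ and frequencies $\kappa_\alpha\to\infty$. There are three cases.
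\begin{itemize}
\item If $a_*(x_0)>0$, the metrics $\kappa_\alpha^2\tilde g_{\kappa_\alpha}$, rescaled about $x_\alpha$, converge in $C^3_{loc}$ to a plane wave metric of amplitude $a_*(x_0)$.
\item If $x_0\in\cO_r$, then $\tilde g_\kappa=g_0$ near $x_0$.
\item If $x_0\in\partial\cO_r$, then $\tilde g_\kappa=g_0^{b_\kappa}$ near $x_0$.
\end{itemize}
In each case $\Theta>0$ at $x_\alpha$ for large $\alpha$. We use Step \ref{Plane} in the first case, and \eqref{WeylWave} with \eqref{Cone} in the third. Thus $\Theta_{\tilde g_\kappa}>0$ everywhere for large $\kappa$.

Suppose that $(D_{\tilde g_\kappa}+\Pi,1)$ fails to have the gap property along a sequence $\kappa_\alpha\to\infty$. Step \ref{Scales} gives a minimal blow-up. In the first case $\kappa_\alpha\eps_\alpha\to0$, and Lemma \ref{Key}(a) applies with $d_\alpha=1/\kappa_\alpha$. In the second case it applies with $d_\alpha$ constant. In the third case Lemma \ref{Key}(c) applies. So we may take $g=\tilde g_\kappa$ with $\kappa$ large.
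\end{proof}

We can now prove (ii). The two properties in Step \ref{Build} persist for the metrics $g^b$ with $b$ close to $1$ in $C^3$. For the gap property, this follows from Step \ref{Profile} and Lemma \ref{Key}(a). Every metric which is $C^3$-close to $g$ is conformal to such a $g^b$. It therefore suffices to derive \eqref{Strict} from the gap property of $(P,1)$, where $P=D_g+\Pi$.

Let $\lambda^{-1}$ be the supremum of $(P^{-1}\varphi,\varphi)$ on the unit sphere of $L^p$, and suppose $\lambda<\Lambda_n$. Ekeland's principle gives a maximizing sequence with $P^{-1}\varphi_\alpha-\lambda^{-1}|\varphi_\alpha|^{p-2}\varphi_\alpha\to0$ in $L^q$. Then $\psi_\alpha=\lambda^{(n+1)/2}P^{-1}\varphi_\alpha$ satisfies $P\psi_\alpha-N(\psi_\alpha)\to0$ in $L^p$, and $\int|\psi_\alpha|^q\to\lambda^n$. Its weak limit vanishes by the gap property. The proof of Step \ref{Profile} then gives a profile of energy at most $\lambda^n$, which contradicts \eqref{Flat}.

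Hence $\lambda\ge\Lambda_n$. A maximizer with $\lambda=\Lambda_n$ would give a nonzero solution of \eqref{Eq}. So $\Lambda_n|(P\psi,\psi)|<\|P\psi\|_p^2$ for all $\psi\ne0$.

Since $P$ is injective, $\Pi$ is injective on $\ker D_g$. As $\dim\ker D_g\ge m_0$, equality holds, and $\Pi$ maps $\ker D_g$ onto the whole range of $\Pi$. We can thus add a harmonic spinor to any $\psi$ so that $\Pi\psi=0$. This changes neither side of \eqref{Strict}, which follows. Part (ii) is proved, subject to Lemma \ref{Key}.

\section{Applications of Theorem \ref{Main}}\label{S3}

Squaring a $2$-form in the Clifford algebra turns \eqref{Theta} into
$$\langle\Theta(W)\psi,\psi\rangle=\frac32\sum_{m,r}\Big|\sum_{i,j}W_{ijmr}e_ie_j\psi\Big|^2-2|W|^2|\psi|^2 .$$
So $\Theta(W)$ has a negative eigenvalue as soon as $W\ne0$ annihilates a nonzero spinor. A metric with a nonzero parallel spinor is Ricci-flat, and its curvature annihilates that spinor. By (i), the spinorial Yamabe problem has a minimizer for every nonflat metric of this kind in dimension $n\ge6$, and for all $C^2$-close metrics. This covers Calabi--Yau and hyperk\"ahler metrics, and those with holonomy $G_2$ or $\mathrm{Spin}(7)$.

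The hypothesis of (i) concerns a single point. It can be arranged by a $C^1$-small change of any metric, by gluing in a small piece of the product of the Eguchi--Hanson metric with $\R^{n-4}$. Together with (ii), this shows that on every closed connected spin manifold of dimension $n\ge6$, existence and nonexistence of minimizers each hold on a nonempty open set of metrics.

Finally, Ammann, Dahl and Humbert \cite{ADH2} study the supremum of $\lambda^+_{\min}$ over the metrics with invertible Dirac operator. Such metrics exist exactly when the $\alpha$-invariant of $M$ vanishes \cite{ADH1}. The metrics of Section \ref{S2} have a kernel of minimal dimension. So for $n\ge6$ this supremum is a maximum, and it is reached on an open set of metrics.

\section{Proof of Lemma \ref{Key}}\label{S4}

We fix a centered bubble $\Psi$ and let $L=D-N'(\Psi)$. By stereographic projection, $\Psi$ becomes a Killing spinor on the unit sphere, with $\nabla_X\Psi=-\frac12X\cdot\Psi$ and $|\Psi|^{q-2}=n/2$. The operator $L$ becomes a self-adjoint elliptic operator there, and $\|\cdot\|$ is a multiple of the $L^2$-norm. The pole is a removable singularity for solutions $v\in L^q$ of $Lv\in L^p$. The first step is a known nondegeneracy property, for which we include a short proof.

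\begin{Step}\label{Nondeg}
The kernel of $L$ in $L^q$ is the tangent space at $\Psi$ to the manifold of bubbles.
\end{Step}

\begin{proof}
On the sphere, $Lv=(D-\frac n2)v-\frac n{n-1}u\Psi$, where $u=\langle v,\Psi\rangle/|\Psi|^2$. For every function $\gamma$, with $\Delta\ge0$,
$$(D-\tfrac n2)\big(d\gamma\cdot\Psi+(n-1)\gamma\Psi\big)=(\Delta\gamma)\Psi .$$
Testing $Lv=0$ against $d\gamma\cdot\Psi+(n-1)\gamma\Psi$ gives $\Delta u=nu$. If $u=0$, then $v$ lies in the $\frac n2$-eigenspace of $D$, which has complex dimension $2^{[n/2]}$, and $v$ is orthogonal to $\Psi$. Hence $\dim_\R\ker L\le(n+1)+(2^{[n/2]+1}-1)$, which is the dimension of the manifold of bubbles.
\end{proof}

Let $\cS$ be the space of smooth trace-free symmetric fields $H$ on $\R^n$ with $|H|\le C\rho^2$ and $|\nabla H|\le C\rho$. For $H\in\cS$ we have $|D[H]\Psi|\le C\rho^{2-n}$, and this function is in $L^p$ because $n>5$. Differentiating \eqref{Trace} along the manifold of bubbles shows that $D[H]\Psi$ is orthogonal to $\ker L$. So $Lv_H=-D[H]\Psi$ has a solution in $L^q$, and
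$$Q(H)=Q_0(H)+(D[H]\Psi,v_H)$$
is a well defined quadratic form. It is continuous under $C^1_{loc}$-convergence with uniform bounds in $\cS$. By \eqref{QW}, $Q(A_W)=c_n\langle\Theta(W)\psi_0,\psi_0\rangle$.

Let $\nabla^{t}_j$ be the spinor derivative of $g_e^{\exp(tA)}$ along the $j$th vector of its frame, and set
$$\Gamma(A,H)=\frac d{dt}\Big|_{t=0}\int\sum_{i,j}H_{ij}\langle e_i\nabla^t_j\Psi,\Psi\rangle .$$
We take the derivative under the integral sign. This is a bilinear form, and $|\Gamma(A_W,H)|\le C|W|\int|H|\rho^{3-2n}$.

For a vector field $Y$, let $\mathcal LY$ be the trace-free symmetric part of $\nabla Y$. On the sphere, every trace-free symmetric $H\in L^2$ has an orthogonal decomposition $H=H^{TT}+\mathcal LY$ with $\dv H^{TT}=0$. Both terms are smooth if $H$ is, and $\|\mathcal LY\|\le C\|\dv H\|_{H^{-1}}$.

\begin{Step}\label{Form}
For $H\in\cS$,
\begin{equation}\label{Polar}
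Q(A_W+H)=Q(A_W)+\Gamma(A_W,H)+Q(H).
\end{equation}
Adding an affine field to $H$ changes neither $Q(H)$ nor $H^{TT}$. If $H$ is invariant under the reflections in $n-2$ mutually orthogonal hyperplanes through $0$, then $Q(H)=\frac1{2n}\|H^{TT}\|^2$.
\end{Step}

\begin{proof}
By continuity we may first cut off all fields radially, so that they are smooth on the sphere. The expressions in \eqref{Change}, and hence $Q$, are conformally covariant. Let $J_g(\psi)=(D_g\psi,\psi)-\frac2q\int|\psi|^q$.

Let $g_t$ be a smooth curve of metrics through the round one, and let $-2H$ be the trace-free part of its initial velocity. Let $\psi_t$ be a smooth curve of spinors through $\Psi$ with $D_{g_t}\psi_t-N(\psi_t)=O(t^2)$. Then
\begin{equation}\label{Second}
J_{g_t}(\psi_t)=\tfrac1n\Lambda_n^n+t^2Q(H)+O(t^3).
\end{equation}
Indeed, after a conformal change, $g_t$ is given by $b=\exp(tH+O(t^2))$ with a trace-free exponent. The velocity $v$ of $\psi_t$ then solves $Lv=-D[H]\Psi$. By \eqref{Change} and \eqref{Trace}, the coefficient of $t$ vanishes, and that of $t^2$ is $Q_0(H)+2(D[H]\Psi,v)+(Lv,v)=Q(H)$.

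Apply \eqref{Second} to the curve obtained by changing the metric first by $e^{tA}$, and then by $e^{tH}$ in the new frame. Computing the left side with two applications of \eqref{Change}, we get
$$Q(A+H)=Q_0(A)+\Gamma(A,H)+Q_0(H)+(D[A+H]\Psi,v_{A+H}).$$
As $D[A_W]\Psi=0$, this yields \eqref{Polar}.

The Killing equation gives $D[H^{TT}]\Psi=0$. So $\psi_t=\Psi$ is admissible in \eqref{Second} for $b=\exp(tH^{TT})$. Pulling this pair back by the flow of a vector field, we find
$$Q(H)=Q(H^{TT})=Q_0(H^{TT}).$$
A trace-free symmetric affine field equals $\mathcal LY$ with $Y$ a quadratic polynomial. Cutting off $Y$ gives the second assertion.

Suppose finally that $H$ is invariant under $y^j\mapsto-y^j$ for $j\ge3$. Then so are $H^{TT}$ and $\tau=\tau_2(H^{TT})$. The element $\int f^2(\tau+2y\wedge\tau-y\tau y)$ of the Clifford algebra is therefore a combination of $1,e_1,e_2,e_1e_2$. But it only has components of degrees $3$ and $4$, so it is zero. By \eqref{Three}, $Q_0(H^{TT})=\frac1{2n}\|H^{TT}\|^2$.
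\end{proof}

\begin{Step}\label{Positive}
Let $H_c(y)=B(c\,\xi\cdot y+\vartheta)$, where $c>0$ and the polarization is constant and compatible with $\pi$. If $\delta$ is small enough, depending only on $n$, then $Q(sA_{W_\pi}+tH_c)>0$ for all $(s,t)\ne(0,0)$.
\end{Step}

\begin{proof}
Let $\pi'$ be as in the definition of compatibility. We first show that, for some $c_0=c_0(n)>0$,
\begin{equation}\label{Coer}
\|(sA_{W_{\pi'}}+tH_c)^{TT}\|^2\ge c_0\big(s^2+t^2\min(1,c^4)\big).
\end{equation}
If not, there is a sequence of data with $s^2+t^2\min(1,c^4)=1$ along which the left side tends to $0$.

Suppose $c$ stays bounded, and subtract from $H_c$ its $1$-jet at $0$. The resulting fields converge in $L^2$ and in $C^\infty_{loc}$. The limit has zero $TT$ part, so its linearized Weyl tensor vanishes. At $0$ this tensor is a nontrivial combination of $W_{\pi'}$ and $W[B(\vartheta)]$, which were shown to be independent in Section \ref{S2}. This is a contradiction.

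Suppose $c\to\infty$. Then $H_c\rightharpoonup0$. Its Euclidean divergence is zero, so its divergence on the sphere is $O(\rho)$. This is bounded in $L^2$, and so tends to $0$ in $H^{-1}$. Thus $\|H_c-H_c^{TT}\|\to0$. Since $|H_c|=1$, the left side of \eqref{Coer} is $s^2\|A_{W_{\pi'}}^{TT}\|^2+t^2\Lambda_n^n+o(1)$. As $A_{W_{\pi'}}^{TT}\ne0$, we again have a contradiction, and \eqref{Coer} is proved.

By Step \ref{Form}, the left side of \eqref{Coer} equals $2nQ(sA_{W_{\pi'}}+tH_c)$. The same step shows that $\Gamma(A_W,\cdot)$ vanishes on affine fields. Hence $|\Gamma(A_W,H_c)|\le C|W|\min(1,c^2)$. By \eqref{Polar}, replacing $\pi'$ by $\pi$ changes $Q$ by at most $C\delta(s^2+t^2\min(1,c^4))$. The step follows for small $\delta$.
\end{proof}

Every constant polarization is compatible with some $\pi$. So $Q(H_c)>0$ and $\Theta(W[B(\vartheta)])>0$ always hold.

We now take a sequence which blows up minimally, and mostly omit the index $\alpha$. The next step shows that the region away from the bubble does not contribute to the leading term of the energy. Let $\sigma\to0$ with $\sigma\ge\eps^2$, and set
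$$R=\sigma^{-9/20},\qquad\theta=\int(1-K)|\psi|^q .$$
Then $\sigma R^2\to0$, $\eps R\to0$ and $R^{-(n-1)/2}=o(\sigma)$.

We consider charts $\{|y|<2R\}$ about $x_\alpha$ in which $\psi_\alpha$ converges to a centered bubble $\Psi$. We assume that in these charts, up to a conformal factor comparable to $\eps^2$, the metric $g_\alpha$ is $(g')^{\exp H}$ with $g'=g_e^{\exp A}$. Here $A$ and $H$ are trace-free and symmetric, and $H$ is written in the frame of $g'$. A prime on $D$, $\nabla$ or $\dv$ refers to $g'$. By \eqref{Change}, $D_{g_\alpha}+\beta_\alpha$ becomes
$$D_\alpha=D[e^A]+\tau(e^A)+D'[e^H-1]+Z,$$
where $Z$ is the sum of $\tau(e^H)$ and of the rescaled $\beta_\alpha$.

\begin{Step}\label{Expand}
Assume that on $\{|y|<2R\}$,
\begin{equation}\label{Bounds}
|A|+|H|\le C\sigma\rho^2,\qquad|\nabla A|+|{\dv}'e^H|\le C\sigma\rho,\qquad|Z|\le C\sigma^2\rho^3 .
\end{equation}
Assume also that $A/\sigma\to A_W$ in $C^1_{loc}$, that $Z/\sigma^2\to0$ locally uniformly, and that $H/\sigma\rightharpoonup H_\infty\in\cS$ with $\tau_2(H_\infty)=0$. Then, with $H$ extended by zero,
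\begin{equation}\label{Obstr}
Q(A_W+H_\infty)+\frac1{2n}\Big\|\frac H\sigma-H_\infty\Big\|^2+\frac{2\theta}{q\sigma^2}\le o(1).
\end{equation}
\end{Step}

\begin{proof}
By Step \ref{Nondeg}, pairing with suitable compactly supported smooth spinors gives a linear map $\ell$ which restricts to a chart of the manifold of bubbles at $\Psi$, and is injective on $\ker L$. Choose bubbles $\Psi_\alpha\to\Psi$ with $\ell(\Psi_\alpha)=\ell(\psi_\alpha)$. Let $\zeta$ be a cutoff equal to $1$ for $|y|\le1$ and supported in $\{|y|<2\}$. Set
$$U=\zeta(y/R)\Psi_\alpha,\qquad v=\psi-U,\qquad F=PU-N(U),$$
so that $\ell(v)=0$. Let $J(\varphi)=(P\varphi,\varphi)-\frac2q\int|\varphi|^q$.

We first estimate $F$ and $J(U)$. We have $\|DU-N(U)\|_p\le CR^{-(n-1)/2}=o(\sigma)$. The $L^1$-norm of $U$ on the manifold is at most $C\eps^{(n+1)/2}R=o(\sigma)$. Hence $\|\Pi U\|_p=o(\sigma)$ and $(\Pi U,U)=o(\sigma^2)$. With \eqref{Bounds}, this gives
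\begin{equation}\label{Res}
\begin{gathered}
\|F-(D_\alpha-D)U\|_p=o(\sigma),\qquad|(D_\alpha-D)U|\le C\sigma\rho^{2-n},\\
\sigma^{-1}(D_\alpha-D)U\rightharpoonup D[A_W+H_\infty]\Psi=D[H_\infty]\Psi .
\end{gathered}
\end{equation}
In particular $\|F\|_p=O(\sigma)$. By \eqref{Trace},
\begin{align*}
\langle(D_\alpha-D)U,U\rangle={}&\tfrac1n\,\zeta(y/R)^2\big(\tr(e^A-1)+\tr(e^H-1)\big)|\Psi_\alpha|^q\\
&+\langle(\tau(e^A)+Z)U,U\rangle+\sum_{i,j}(e^H-1)_{ij}\langle e_i(\nabla'_j-\partial_j)U,U\rangle .
\end{align*}
Each term is bounded by $C\sigma^2\rho^{5-2n}$, which is integrable. The cutoff changes the Euclidean value of $J$ by $O(R^{-n})=o(\sigma^2)$. Therefore
\begin{equation}\label{JU}
J(U)=\frac{\Lambda_n^n}n+\sigma^2\Big(Q_0(A_W)+\Gamma(A_W,H_\infty)+\frac1{2n}\Big\|\frac H\sigma\Big\|^2+o(1)\Big).
\end{equation}

Next we show that there is only one bubble. The spinors $K^{1/q}\psi$ tend to $\Psi$ locally in measure, and their total $L^q$-norm is at most that of $\Psi$. So $\|K^{1/q}\psi-U\|_q\to0$, and then $\|KN(\psi)-N(U)\|_p\to0$. Thus $\|Pv\|_p\to0$, and \eqref{Inv} gives $\|v\|_q\to0$. It follows that $\theta\to0$.

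Since $2<q\le3$, the map $N'$ is H\"older continuous with exponent $q-2$. Hence
\begin{equation}\label{Eqv}
Pv-N'(U)v=-F-(1-K)N(\psi)+O(|v|^{q-1}),
\end{equation}
where $\|(1-K)N(\psi)\|_p\le\theta^{1/p}$. We claim that
\begin{equation}\label{Estv}
\|v\|_q\le C(\sigma+\theta^{1/p}).
\end{equation}
If not, $\hat v=v/\|v\|_q$ satisfies $\|P\hat v-N'(U)\hat v\|_p\to0$. The coefficients of $D_\alpha$ tend locally uniformly to those of $D$. By interior estimates, $\hat v$ is bounded in $W^{1,p}_{loc}$, so it converges in $L^2_{loc}$. Its limit lies in $\ker L\cap\ker\ell=\{0\}$. As $|N'(U)|\le C\rho^{-2}\in L^n$, we get $\|N'(U)\hat v\|_p\to0$. This contradicts \eqref{Inv} and proves \eqref{Estv}.

The H\"older continuity of $N'$ also gives
$$J(\psi)-J(U)=\big(F-(1-K)N(\psi),v\big)+O(\|v\|_q^q).$$
On the other hand, \eqref{Eq} gives $J(\psi)\le\frac1n\Lambda_n^n-\frac2q\theta$. Using \eqref{Estv} and $\theta^{1/p}=o(\theta^{1/2})$, we obtain
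\begin{equation}\label{Bal}
J(U)-\tfrac1n\Lambda_n^n+(F,v)+\tfrac2q\theta\le o(\sigma^2+\theta).
\end{equation}
By \eqref{Res}, \eqref{JU} and \eqref{Estv}, this forces $\theta=O(\sigma^2)$. Hence $\theta^{1/p}=o(\sigma)$, and $v/\sigma$ is bounded in $L^q$.

As above, $v/\sigma$ converges in $L^2_{loc}$. By \eqref{Eqv}, its limit $v_\infty$ solves $Lv_\infty=-D[H_\infty]\Psi$. The pointwise bound in \eqref{Res} then gives $\sigma^{-2}(F,v)\to(D[H_\infty]\Psi,v_\infty)$. We insert this and \eqref{JU} into \eqref{Bal}. Since
$$\|H/\sigma\|^2=\|H_\infty\|^2+\|H/\sigma-H_\infty\|^2+o(1)$$
and $\tau_2(H_\infty)=0$, formula \eqref{Polar} yields \eqref{Obstr}.
\end{proof}

\begin{Step}\label{End}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, there are charts to which Step \ref{Expand} applies and for which \eqref{Obstr} fails. Hence Lemma \ref{Key} is true.
\end{Step}

\begin{proof}
For all the charts below, the transition from the variable used to define minimal blow-up tends to a linear map, and the change of frame tends to a constant. So the profile remains a centered bubble.

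In case (a), take adapted coordinates for $d_\alpha^{-2}g_\alpha$ at $x_\alpha$, and write them as $(\eps/d_\alpha)y$. Let $\sigma=(\eps/d_\alpha)^2$ and $H=Z=0$. Then \eqref{Obstr} and \eqref{QW} contradict $\Theta>0$.

In cases (b) and (c), let $x$ be adapted coordinates for $g$ at $x_\alpha$. Let $W_0=W_g(x_0)$, and let $a_\alpha$ be the amplitude at $x_\alpha$. Given scales $d\to0$, write $x=dz$ and $\tilde a=d^2+a_\alpha$. Since $a=\chi^3$ and $\chi\le a_\alpha^{1/3}+C|x|$, we have in the chart
\begin{equation}\label{Amp}
\begin{gathered}
a\le C\tilde a(1+|z|)^2,\qquad d\,(a+|\nabla_xa|)\le C\tilde a(1+|z|),\\
(a-a_\alpha)/\tilde a\to0\quad\text{in $C^3_{loc}$ with respect to $z$.}
\end{gathered}
\end{equation}
Let $s=\lim d^2/\tilde a$ and $t=1-s$.

In case (b), take $d=\eps$, $y=z$, $\sigma=\tilde a$ and $H=0$. Then $|Z|\le C\eps a^2$, so Step \ref{Expand} applies with $W=sW_0$, by \eqref{Amp}. The lower bound on $1-K$ gives $\liminf\theta/\sigma^2\ge t^2/C$. Thus $s^2Q(A_{W_0})+t^2/C\le0$, which is impossible.

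Consider case (c), and assume first that $\kappa\eps$ does not tend to $0$. Take again $d=\eps$, $y=z$ and $\sigma=\tilde a$, now with $H=\log b_\kappa$. By \eqref{Lower} and \eqref{Amp}, Step \ref{Expand} applies with $W=sW_0$, and $H/\sigma-tB(\kappa\phi)\to0$ locally uniformly. Under the second alternative in (c) we have $s=0$. If $\kappa\eps$ has a finite limit, then $H_\infty=tH_c$ for some $c>0$, and $\tau_2(H_c)=0$ because the $B_i$ commute. Then \eqref{Obstr} contradicts Step \ref{Positive}. If $\kappa\eps\to\infty$, then $H_\infty=0$ and $|H/\sigma|\to t$. Then \eqref{Obstr} gives $s^2Q(A_{W_0})+t^2\Lambda_n^n/(2n)\le0$, again impossible.

Assume finally that $\kappa\eps\to0$ in case (c). Take $d=1/\kappa$ and $\sigma=\tilde a\kappa^2\eps^2\ge\eps^2$. With $\zeta$ as in Step \ref{Expand}, we absorb the part $\zeta(z)\log b_\kappa$ of the wave into the background metric $g'$, and we let $H=(1-\zeta(z))\log b_\kappa$.

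In the variable $z$, the field $A$ of this background is $O(\tilde a)$ in $C^3(\{|z|\le2\})$. The cubic map which makes the coordinates adapted at $0$ is thus within $O(\tilde a)$ of the identity. We glue it to the identity inside $\{|z|<1\}$, and still call the new coordinates $z$. Then, throughout the chart,
$$|A|\le C\tilde a|z|^2,\qquad|\nabla_zA|\le C\tilde a|z| .$$
By \eqref{WeylWave}, the $2$-jet of $A/\tilde a$ at $0$ tends to $A_W$, where $W=sW_0+tW[B(\vartheta)]$ for some $\vartheta$.

The field $H$ vanishes for $|z|\le1$. In the units of $z$, it satisfies
$$|H|\le C\tilde a|z|^2,\qquad|{\dv}'e^H|\le C\tilde a|z|,\qquad|\tau(e^H)|\le C\tilde a^2|z|^3 .$$
For $1\le|z|\le2$, this is because $H=O(\tilde a)$ in $C^1$. For $|z|\ge2$, it follows from \eqref{Lower} and \eqref{Amp}. In the variable $y=z/(\kappa\eps)$ these bounds become \eqref{Bounds}, and $H$ and $Z$ vanish on each compact set for large $\alpha$. Step \ref{Expand} gives $Q(A_W)\le0$. Once more $s=0$ under the second alternative in (c), so this contradicts \eqref{QW} and \eqref{Cone}.
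\end{proof}

The assumption $n\ge6$ is used in two ways. It makes $\rho^{5-2n}$ integrable, so that the curvature term $\eps^4$ dominates the contribution $\eps^{n-1}$ of the rest of the manifold. It also leaves room for a polarization on the complement of finitely many balls. We do not treat the dimensions $n\le5$, where the mass endomorphism of \cite{AHM} is at least as large as the curvature term. Theorem \ref{Main} also says nothing about solutions of $D_g\psi=N(\psi)$ whose energy exceeds $\Lambda_n^n$.

\begin{thebibliography}{99}

\bibitem{Amm1} B. Ammann, A spin-conformal lower bound of the first positive Dirac eigenvalue, Differential Geom. Appl. 18 (2003), 21--32.

\bibitem{Amm2} B. Ammann, The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions, Comm. Anal. Geom. 17 (2009), 429--479; arXiv:math/0309061.

\bibitem{ADHH} B. Ammann, M. Dahl, A. Hermann and E. Humbert, Mass endomorphism, surgery and perturbations, Ann. Inst. Fourier 64 (2014), 467--487.

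\bibitem{ADH1} B. Ammann, M. Dahl and E. Humbert, Surgery and harmonic spinors, Adv. Math. 220 (2009), 523--539.

\bibitem{ADH2} B. Ammann, M. Dahl and E. Humbert, Surgery and the spinorial $\tau$-invariant, arXiv:0710.5673.

\bibitem{AGHM} B. Ammann, J.-F. Grosjean, E. Humbert and B. Morel, A spinorial analogue of Aubin's inequality, Math. Z. 260 (2008), 127--151.

\bibitem{AHM} B. Ammann, E. Humbert and B. Morel, Mass endomorphism and spinorial Yamabe type problems on conformally flat manifolds, Comm. Anal. Geom. 14 (2006), 163--182.

\bibitem{Aub} T. Aubin, \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire, J. Math. Pures Appl. 55 (1976), 269--296.

\bibitem{BMW} W. Borrelli, A. Malchiodi and R. Wu, Ground state Dirac bubbles and Killing spinors, Comm. Math. Phys. 383 (2021), 1151--1180.

\bibitem{BG} J.-P. Bourguignon and P. Gauduchon, Spineurs, op\'erateurs de Dirac et variations de m\'etriques, Comm. Math. Phys. 144 (1992), 581--599.

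\bibitem{DLV} R. J. Downes, M. Levitin and D. Vassiliev, Spectral asymmetry of the massless Dirac operator on a 3-torus, J. Math. Phys. 54 (2013), 111503.

\bibitem{FLV} Y.-L. Fang, M. Levitin and D. Vassiliev, Spectral analysis of the Dirac operator on a 3-sphere, arXiv:1605.08589.

\bibitem{Ger} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, ESAIM Control Optim. Calc. Var. 3 (1998), 213--233.

\bibitem{Heb} E. Hebey, Sharp Sobolev inequalities for vector valued maps, Math. Z. 253 (2006), 681--708.

\bibitem{Hij} O. Hijazi, A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors, Comm. Math. Phys. 104 (1986), 151--162.

\bibitem{ISX} T. Isobe, Y. Sire and T. Xu, Non-compactness results for the spinorial Yamabe-type problems with non-smooth geometric data, J. Funct. Anal. 287 (2024).

\bibitem{IX} T. Isobe and T. Xu, Solutions of spinorial Yamabe-type problems on $S^m$: perturbations and applications, arXiv:2304.02807.

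\bibitem{Nas} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

\bibitem{SX} Y. Sire and T. Xu, On the B\"ar--Hijazi--Lott invariant for the Dirac operator and a spinorial proof of the Yamabe problem, preprint.

\bibitem{Tar} L. Tartar, The general theory of homogenization, Springer, 2009.

\bibitem{WX} J. Wei and T. Xu, Noncompactness and a sharp dimension threshold for the spinorial Yamabe equation, arXiv:2611.38828.

\end{thebibliography}

\end{document}
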